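\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Lc}{\mathcal L}
\newcommand{\OKs}{O_{K,S}}
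\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ch}{CC}

\begin{document}

\title[The Shafarevich conjecture for varieties generically finite over a torus]{The Shafarevich conjecture for log canonically polarized varieties that are generically finite over a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich conjecture for log canonically polarized pairs whose interior has a proper, generically finite map to an algebraic torus. No condition is imposed on dimension, Hodge numbers or monodromy. The proof goes through a finiteness theorem for perverse sheaves on tori, which we deduce from the subspace theorem.
\end{abstract}

\maketitle

\section{Introduction}

A number field has only finitely many curves of given genus $g\geq 2$ with good reduction outside a given finite set of places. This was conjectured by Shafarevich and proved by Faltings \cite{Fal83}. The Lang--Vojta conjecture predicts the same finiteness for any class of varieties with hyperbolic moduli, and in particular for canonically polarized varieties and pairs.

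Most of the known cases in higher dimension come from one of two sources. The first is a period map to the moduli of abelian varieties. This covers K3 surfaces \cite{And96}, complete intersections of Hodge level at most one \cite{JL17} and many Fano threefolds \cite{JL18}, including those of Picard rank $1$, index $1$ and degree $4$ treated by Licht \cite{Lic22}. It needs very special Hodge numbers. The second is the $p$-adic method of Lawrence and Venkatesh \cite{LV20}. It was applied to hypersurfaces in abelian varieties by Lawrence and Sawin \cite{LS20}, to varieties with globally generated cotangent bundle by Kr\"amer and Maculan \cite{KM25}, and to nondegenerate hypersurfaces in tori by Ji \cite{Ji24}. These works rest on big monodromy theorems and on inequalities between Hodge numbers, and they concern unramified maps to the group.

Here we treat maps to a torus $T=\Gm^r$ that may be ramified, may contract subvarieties and may have singular image of any codimension. A \emph{$T$-pair} $(Y,D,a)$ is a smooth projective variety $Y$ with a simple normal crossings divisor $D$ and a proper morphism $a\colon Y\setminus D\to T$. It is \emph{canonically polarized} if $K_Y+D$ is ample. Definitions \ref{d:pair} and \ref{d:complexity} give the relative notion, which expresses good reduction, and the notion of complexity, which takes the place of the genus.

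\begin{Th}[Shafarevich conjecture for pairs generically finite over a torus]\label{t:shaf}
Let $K$ be a number field, $S$ a finite set of places of $K$ and $d$ a positive integer. Consider the canonically polarized $T$-pairs over $\OKs$ of complexity at most $d$ whose generic fibre $(Y,D,a)$ has the property that $a$ is generically finite onto its image. Up to isomorphism over $\overline K$ and translation in $T$, there are only finitely many such generic fibres.
\end{Th}

We deduce this from a statement about arbitrary families of $T$-pairs, in which neither ampleness nor generic finiteness is assumed. For $t\in T$ we write $t\cdot P$ for the translate by $t$ of a complex $P$ on $T$.

\begin{Th}[Finiteness for perverse sheaves on tori]\label{t:sheaves}
Let $X$ be a smooth variety over $\overline\QQ$ with dense integral points, and let $(\Yc,\Dc,a)$ be a $T$-pair over $X$. After replacing $X$ by a connected finite \'etale cover, there are simple perverse sheaves $P_i$ on $T$, integers $n_i$ and morphisms $t_i\colon X\to T$ such that
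\[
Ra_{x*}\CC\;\cong\;\bigoplus_i t_i(x)\cdot P_i[n_i]
\]
for all complex points $x$ of a dense open subset of $X$.
\end{Th}

The proof uses neither Faltings's theorem nor $p$-adic Hodge theory. To a simple summand of $Ra_*\CC$ we attach its critical points with respect to the invariant one-forms on $T$. They define regular functions on $X$, and we must show that these are constant once the summand has been suitably translated. Twisting by a very general character of $\pi_1(T)$ gives a local system on $X$. Its monodromy around a pole of one of our functions records the valuations of the critical points (Proposition \ref{p:monodromy}), and has an eigenspace with infinite orbit under $\pi_1(X)$ (Proposition \ref{p:orbit}). The polar divisor therefore splits into arbitrarily many components in finite \'etale covers, which the subspace theorem forbids. The translations $t_i$ are then removed with the help of results on $S$-units and of the hyperbolicity theorem of Wei and Wu \cite{WW18}.

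Several ideas come from earlier work. The use of twists by characters in this problem is due to Lawrence and Sawin \cite{LS20}. Splitting the boundary in a cover before applying Diophantine approximation goes back to Faltings \cite{Fal02} and Corvaja--Zannier \cite{CZ02}. It was developed in \cite{Lev09,Aut09,AM22}, and Section \ref{s:subspace} is a variant of their method. Covers cut out by monodromy were used to count integral points in \cite{ELV23}. The description of the Mellin transform as a difference module is due to Loeser and Sabbah \cite{LoS91}.

Our results are ineffective, and the method needs non-constant units. In particular, it does not settle the conjecture of Javanpeykar and Loughran \cite{JL17} for smooth hypersurfaces in projective space.

\section{Families of pairs over a torus}

Throughout, $k=\overline\QQ\subseteq\CC$. Varieties are irreducible and defined over $k$ unless stated otherwise. Constructible sheaves have complex coefficients and live on the complex points, and $\pi_1$ is the topological fundamental group. The coordinates on $T$ are $z_1,\dots,z_r$, and $\mathfrak t^*$ is the space of invariant one-forms on $T$.

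\begin{Def}\label{d:pair}
A \emph{$T$-pair} $(\Yc,\Dc,a)$ over a scheme $B$ consists of
\begin{enumerate}
\item a smooth projective morphism $f\colon\Yc\to B$ with geometrically connected fibres,
\item a divisor $\Dc=\sum\Dc_i$ such that the intersection of any $j$ of the $\Dc_i$ is empty or smooth over $B$ of codimension $j$,
\item a morphism $a\colon\Uc=\Yc\setminus\Dc\to T$ such that $(a,f)\colon\Uc\to T\times B$ is proper.
\end{enumerate}
It is \emph{canonically polarized} if $\omega_{\Yc/B}(\Dc)$ is relatively ample.
\end{Def}

\begin{Def}\label{d:complexity}
A $T$-pair over $\OKs$ has \emph{complexity at most $d$} if $\Yc$ embeds into $\PP^d_{\OKs}$ in such a way that $\Yc_K$ and $\Dc_K$ have degree at most $d$, and the zeros and poles of the functions $a^*z_j$ have order at most $d$.
\end{Def}

A variety has \emph{dense integral points} if it has a finite type model over some ring $\OKs$ whose $\OKs$-points are Zariski dense. This property passes to resolutions of singularities and, by the Chevalley--Weil theorem, to connected finite \'etale covers.

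\subsection*{Perverse sheaves on a torus}

For $s\in\CC^r$ let $L_s$ be the rank one local system on $T$ with monodromy $e^{2\pi i s_j}$ around $z_j=0$. We say that a statement holds for \emph{very general} $s$ if it holds outside a countable union of proper closed analytic subsets. The coordinates of a very general $s$ are algebraically independent over $k$.

Let $P$ be a perverse sheaf on $T$, let $e(P)=\chi(T,P)$, and let $\Ch(P)$ be its characteristic cycle in $T\times\mathfrak t^*$. We use three facts. The first is due to Franecki and Kapranov \cite{FK00}. The other two are due to Gabber and Loeser \cite{GL96}; see \cite{LoS91,LMW21} for complex coefficients.
\begin{enumerate}[label=(T\arabic*)]
\item For general $\eta\in\mathfrak t^*$, the fibre of $\Ch(P)$ over $\eta$ is an effective zero-cycle $c(P,\eta)$ on $T$ of degree $e(P)$. We call its points the \emph{critical points} of $P$.
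\item For very general $s$, the map $H^i_c(T,P\otimes L_s)\to H^i(T,P\otimes L_s)$ is bijective. Both sides vanish for $i\neq0$ and have dimension $e(P)$ for $i=0$.
\item If $P$ is simple and $e(P)=0$, then $P\cong L[1]\boxtimes P'$ for some splitting $T=\Gm\times T'$ and some rank one local system $L$ on $\Gm$.
\end{enumerate}

\subsection*{Constituents}

Let $(\Yc,\Dc,a)$ be a $T$-pair over a smooth variety $X$. By the decomposition theorem \cite{BBD82}, $R(a,f)_*\CC$ is a direct sum of shifts of simple perverse sheaves on $T\times X$. Those whose support dominates $X$ are the \emph{constituents} of the pair. If $\Pc$ is a constituent and $x$ is general, then $P_x=\Pc|_{T\times x}[-\dim X]$ is perverse. It is semisimple, being a shifted direct summand of $Ra_{x*}\CC$.

\begin{Def}
A simple perverse sheaf $\Qc$ on $T\times X$ is \emph{geometric} if there are a torus $H$ and a rank one local system $L$ on $H$ such that $L[\dim H]\boxtimes\Qc$ is a constituent of an $(H\times T)$-pair over $X$. Its \emph{rank} is $e=e(Q_x)$ for general $x$.
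\end{Def}

Restricting to $1\times T\times X$, we see that a geometric sheaf is a shifted direct summand of the direct image of a constant sheaf under a proper morphism of $k$-schemes of finite type. Hence its $\mathcal D$-module is defined over $k$, and the nearby cycles of any pull-back of it have quasi-unipotent monodromy. Translation by a morphism $X\to T$ preserves geometric sheaves.

\begin{Lemma}\label{l:positive}
Every constituent $\Pc$ is of the form $L[\dim H]\boxtimes\Qc$, where $T=H\times T'$ and $\Qc$ is a geometric sheaf of positive rank on $T'\times X$.
\end{Lemma}

\begin{proof}
Write $\Pc=L[\dim H]\boxtimes\Qc$ with $\dim H$ maximal, and suppose that $\Qc$ has rank $0$. Let $x$ be very general. By (T1), all simple summands of $Q_x$ have Euler characteristic $0$. By (T3), one of them is of the form $L'[1]\boxtimes Q'$ for a splitting $T'=\Gm\times T''$. Let $q$ denote the projection along $\Gm$. Then ${}^pH^{-1}Rq_*(L'^{-1}\otimes Q_x)\neq0$.

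Generic base change holds over an open subset of $X$ that does not depend on $L'$, and there are only countably many $q$. So $\Qc'={}^pH^{-1}Rq_*(L'^{-1}\otimes\Qc)$ is non-zero. Now $q^*\Qc'[1]$ is a subobject of $L'^{-1}\otimes\Qc$ by \cite[4.2.6]{BBD82}, and the two are equal because $\Qc$ is simple. This contradicts the maximality of $H$.
\end{proof}

For the rest of this section and in the next, $\Qc$ is a geometric sheaf of rank $e>0$ on $T\times X$, arising from a pair $(\Yc,\Dc,(a_H,a))$, and $\pr\colon T\times X\to X$ is the projection. The next two lemmas hold on all of $X$, not only on an open subset. This is how good reduction enters.

\begin{Lemma}\label{l:lisse}
For very general $s$ we have $R\pr_*(\Qc\otimes L_s)=\HH_s[\dim X]$, where $\HH_s$ is a local system of rank $e$ on $X$ with general fibre $H^0(T,Q_x\otimes L_s)$.
\end{Lemma}

\begin{proof}
By the K\"unneth formula, the complex is a shifted direct summand of the direct image of $a_H^*L^{-1}\otimes a^*L_s$ under $\Uc\to X$. Since $(\Yc,\Dc)\to X$ is topologically locally trivial, this direct image commutes with base change and has locally constant cohomology sheaves. Now apply (T2) to one general fibre.
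\end{proof}

\subsection*{Critical points}

We fix a dense affine open subset $X^\circ\subseteq X$ over which the $Q_x$ are perverse, and over which the cycles $\Ch(Q_x)$ are the fibres of one cycle whose components are flat over $X^\circ$. We shrink $X^\circ$ whenever convenient. Consider the following polynomial in $u_0,\dots,u_r$ and the following point of $T$:
\[
\Theta(x,\eta)=\prod_{z\in c(Q_x,\eta)}(u_0+u_1z_1+\dots+u_rz_r),\qquad \nu(x,\eta)=\prod_{z\in c(Q_x,\eta)}z .
\]
Points are counted with multiplicity. Both expressions depend rationally on $(x,\eta)$, and we may assume that the formulas hold for every $x\in X^\circ$ and general $\eta$.

\begin{Lemma}\label{l:regular}
There is a complement $\Xi\subseteq\mathfrak t^*$ of finitely many hyperplanes such that the coefficients of $\Theta$ are regular on $X\times\Xi$ and $\nu$ is a morphism $X\times\Xi\to T$.
\end{Lemma}

\begin{proof}
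We may take the $\Dc_i$ irreducible. Let $\rho_i\in\ZZ^r$ be the vector of orders of the $a^*z_j$ along $\Dc_i$. Let $\Xi$ be the set of $\eta$ with $\langle\eta,\rho_i\rangle\neq0$ whenever $\rho_i\neq0$. Let $\mathcal N\subseteq\Yc\times\Xi$ be the zero locus of $a^*\eta$, viewed as a section of $\Omega^1_{\Yc/X}(\log\Dc)$. It is proper over $X\times\Xi$. The residue of $a^*\eta$ along $\Dc_i$ is $\langle\eta,\rho_i\rangle$, so $\mathcal N$ misses every $\Dc_i$ with $\rho_i\neq0$. Away from these divisors, $a$ is a morphism to $T$. The image of $\mathcal N$ in $T\times X\times\Xi$ is thus proper and affine, hence finite, over $X\times\Xi$.

By the estimate for the singular support of a proper direct image \cite[Proposition~5.4.4]{KS90}, this image contains all critical points. Their coordinates and the inverses of their coordinates are therefore integral over the local rings of $X\times\Xi$. As $X\times\Xi$ is normal, the lemma follows.
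\end{proof}

A unit on a product of varieties is a product of units, so $\nu(x,\eta)=\nu_1(x)\nu_2(\eta)$. We call $\Qc$ \emph{centred} if $\nu_1$ is constant. On a finite \'etale cover of $X$ we can write $\nu_1=t^e$, and then the translate of $\Qc$ by $t^{-1}$ is centred.

Expand the coefficients of $\Theta$ in a $k$-basis of $\Oc(\Xi)$. The finitely many functions in $\Oc(X)$ that occur define a morphism
\[
\Phi\colon X\to\Af^M .
\]
For $x\in X^\circ$, the value $\Phi(x)$ determines $c(Q_x,\eta)$ for general $\eta$.

\section{The monodromy of the Mellin transform}

An \emph{arc} $\gamma$ is a morphism from a smooth curve to $X^\circ$, together with a point of the smooth completion of the curve, all defined over $k$. Let $\tau$ be a local parameter at this point. We also write $\gamma$ for the loop given by a small circle around $\tau=0$. For very general $\eta$, the $e$ points of $c(Q_{\gamma(\tau)},\eta)$ are $r$-tuples of Puiseux series in $\tau$. We call their orders $p\in\QQ^r$ the \emph{vertices} of $\gamma$.

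\begin{Lemma}\label{l:vertices}
If $\Phi\circ\gamma$ is constant, then all vertices of $\gamma$ are $0$. If $\Qc$ is centred and $\Phi\circ\gamma$ has a pole at $\tau=0$, then $\gamma$ has two distinct vertices.
\end{Lemma}

\begin{proof}
In the first case the critical points do not depend on $\tau$. In the second case some coefficient of $\Theta(\gamma(\tau),\eta)$ has a pole for general $\eta$, so some vertex is non-zero. On the other hand, the vertices add up to $0$.
\end{proof}

\begin{Prop}[Local monodromy]\label{p:monodromy}
Let $s$ be very general. For $p\in\QQ^r$ let $W_p$ be the sum of the generalized eigenspaces of $\gamma$ on $\HH_s$ whose eigenvalue is $e^{2\pi i\langle s,p\rangle}$ times a root of unity. Then $\dim W_p$ is the multiplicity of $p$ as a vertex of $\gamma$, and the fibre of $\HH_s$ is the direct sum of the $W_p$.
\end{Prop}

\begin{proof}
After a ramified base change we may assume that the vertices lie in $\ZZ^r$. Let $p$ be a vertex, of multiplicity $e_p$. Let $\Fc$ be the pull-back of $\Qc[-\dim X]$ under $(z,\tau)\mapsto(\tau^pz,\gamma(\tau))$, and let $\psi\Fc$ be its complex of nearby cycles at $\tau=0$. This is a perverse sheaf on $T$ with quasi-unipotent monodromy. By \cite{Gin86}, its characteristic cycle is
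\[
\Ch(\psi\Fc)=\lim_{\tau\to0}\tau^{-p}\cdot\Ch(Q_{\gamma(\tau)}).
\]
Over a general $\eta$, the degree of the right hand side is the number of critical points $z(\tau)$ for which $\tau^{-p}z(\tau)$ has a limit in $T$. So $e(\psi\Fc)=e_p$ by (T1).

The base change maps for nearby cycles give a sequence
\[
R\Gamma_c(T,\psi\Fc\otimes L_s)\to\psi R\pr_!(\Fc\otimes L_s)\to\psi R\pr_*(\Fc\otimes L_s)\to R\Gamma(T,\psi\Fc\otimes L_s),
\]
compatible with monodromy. The composite is the natural map, which is an isomorphism by (T2). The third term therefore contains a subspace of dimension $e_p$ with quasi-unipotent monodromy. The pull-back of $L_s$ under $(z,\tau)\mapsto\tau^pz$ is the external product of $L_s$ with the rank one local system of monodromy $e^{2\pi i\langle s,p\rangle}$. Hence $\dim W_p\geq e_p$. The sum of the $W_p$ is direct, because $1,s_1,\dots,s_r$ are linearly independent over $\QQ$. Since $\sum e_p=e$, we have equality throughout.
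\end{proof}

There are only countably many arcs, so a very general $s$ works for all of them.

\subsection*{The difference structure}

Let $\mathcal M$ be the module of global sections on $T\times X^\circ$ of the regular holonomic $\mathcal D$-module over $k$ that corresponds to $\Qc$. It is a simple module over the ring generated by the differential operators on $X^\circ$, the functions $z_j^{\pm1}$ and the operators $\theta_j=z_j\partial_{z_j}$. Put $F=k(\theta_1,\dots,\theta_r)$ and
\[
\Hc=F\otimes_{k[\theta]}\mathcal M .
\]
Embed $F$ into $\CC$ by $\theta\mapsto s$, with $s$ very general. The direct image of $\mathcal M_\CC\otimes z^{-s}$ under $\pr$ is the Koszul complex of the operators $\theta_j-s_j$ on $\mathcal M_\CC$. Since $\CC$ is flat over $k[\theta]$, its only cohomology is $\Hc_\CC=\CC\otimes_F\Hc$. So $\Hc$ is a connection of rank $e$ on $X^\circ_F$ with regular singularities, and $\HH_s$ is the local system of $\Hc_\CC$.

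The $k[\theta]$-torsion of $\mathcal M$ is a $\mathcal D$-submodule, and it is proper because $e>0$. Hence $\mathcal M\subseteq\Hc$. For $m\in\ZZ^r$, multiplication by $z^m$ extends to a horizontal bijection of $\Hc$ that is semilinear for $\theta\mapsto\theta-m$.

By the \emph{exponents} of a regular connection along an arc we mean the classes $\alpha$ modulo $\ZZ$ such that $e^{2\pi i\alpha}$ is an eigenvalue of the monodromy. They can be computed algebraically, as the negatives of the eigenvalues of a residue \cite{Del70}.

\begin{Prop}[Infinite orbits]\label{p:orbit}
Assume that $\Qc$ remains simple on every connected finite \'etale cover of $X$. Let $\gamma$ be an arc with two distinct vertices, and let $p$ be one of them. Then for very general $s$ the orbit of $W_p$ under $\pi_1(X)$ is infinite.
\end{Prop}

\begin{proof}
Suppose that the orbit is finite. Passing to a finite \'etale cover and lifting the arc, we may assume that $W_p$ is invariant. By regularity it is the fibre of an algebraic subconnection $\Wc_\CC\subseteq\Hc_\CC$, and $0\neq\Wc_\CC\neq\Hc_\CC$ by Proposition \ref{p:monodromy}.

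Now $\Wc_\CC$ is the largest subconnection whose exponents along $\gamma$ all lie in $\langle s,p\rangle+\QQ$. This description is invariant under $\Aut(\CC/F)$, so $\Wc_\CC$ comes from a subconnection $\Wc\subseteq\Hc$. It is also invariant under $\theta\mapsto\theta-m$, since $\langle m,p\rangle\in\QQ$. So $z^m\Wc=\Wc$ for all $m\in\ZZ^r$. Then $\mathcal M\cap\Wc$ is a non-zero proper $\mathcal D$-submodule of $\mathcal M$, which is impossible.
\end{proof}

\begin{Prop}[Rigidity]\label{p:rigid}
If all vertices of all arcs are $0$, then over $X^\circ$ we have $\Qc\cong Q\boxtimes\LL[\dim X]$, for a simple perverse sheaf $Q$ on $T$ and a local system $\LL$ on $X^\circ$.
\end{Prop}

\begin{proof}
Let $\overline X$ be a smooth projective compactification of $X^\circ$ with normal crossings boundary. By Proposition \ref{p:monodromy}, the exponents of $\Hc$ along the boundary are rational. Let $\overline\Hc$ be Deligne's logarithmic extension to $\overline X_F$, whose residues have eigenvalues in $[0,1)\cap\QQ$. By its uniqueness, $z^m$ extends to a semilinear automorphism of $\overline\Hc$.

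Spread $\overline\Hc$ out to a family $(\overline\Hc_\sigma)$ of logarithmic connections on $\overline X$, parametrized by a dense open subset of $\Spec k[\theta]$. Since $\overline X$ is projective, the set of pairs $(\sigma,\sigma')$ with $\overline\Hc_\sigma\cong\overline\Hc_{\sigma'}$ is constructible and defined over $k$. It contains $(s,s+m)$ for all $m\in\ZZ^r$, so it is dense. It therefore contains a point $(s,\sigma)$ with $\sigma\in k^r$. In other words, $\Hc_\CC$ is isomorphic to a connection defined over $k$.

Let $\Lc$ be a simple subconnection of $\Hc_\sigma$. The formation of horizontal homomorphisms commutes with extension of the field of constants, so there is a non-zero horizontal map $\Lc\to\Hc$. After clearing denominators it takes values in $\mathcal M$. The evaluation map
\[
\Hom_\nabla(\Lc,\mathcal M)\otimes_k\Lc\to\mathcal M
\]
is a non-zero map of $\mathcal D$-modules on $T\times X^\circ$. It is injective because $\Lc$ is simple with endomorphism ring $k$, and surjective because $\mathcal M$ is simple.
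\end{proof}

\section{Integral points and covers that split the boundary}\label{s:subspace}

We use the subspace theorem in the following form; see \cite[Chapter~7]{BG06}. Let $S$ contain the archimedean places of $K$, let $\epsilon>0$, and for $v\in S$ let $\ell_{v,1},\dots,\ell_{v,n}$ be linearly independent linear forms on $K^n$. Then the non-zero $y\in\OKs^n$ with
\[
\prod_{v\in S}\prod_{j=1}^n|\ell_{v,j}(y)|_v\leq\Big(\prod_{v\in S}\|y\|_v\Big)^{-\epsilon}
\]
lie in finitely many hyperplanes.

Let $V\subseteq\Af^l$ be a closed subvariety of dimension $m\geq1$ and let $V^\circ\subseteq V$ be a smooth dense open subset. Let $\overline V$ be a smooth projective compactification of $V^\circ$ with simple normal crossings boundary, such that the inclusion into $\Af^l$ extends to a morphism $\overline V\to\PP^l$. Let $\Delta=\sum a_i\Delta_i$ be the pull-back of the hyperplane at infinity. It is nef and big.

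\begin{Prop}\label{p:subspace}
There is a constant $c$, depending only on $(\overline V,\Delta)$, with the following property. Let $W^\circ\to V^\circ$ be a connected finite \'etale Galois cover with group $G$, in which the decomposition group $G_i$ of each $\Delta_i$ has index greater than $c$. Then for all $K$ and $S$, the points of $W^\circ(K)$ whose image lies in $\Af^l(\OKs)$ are not Zariski dense.
\end{Prop}

\begin{proof}
Choose a very ample divisor $A_0$ such that $A_0-\Delta$ and all $A_0+\Delta_i$ are base point free, and put $A=(1+3\max a_i)A_0$. Then $NA-(N\Delta-j\Delta_i)$ is base point free for $0\leq j\leq3Na_i$. We take
\[
c=6m\,(A^{m-1}\cdot\Delta)/\Delta^m .
\]

Let $\pi\colon W\to\overline V$ be the normalization of $\overline V$ in $W^\circ$. Locally, $\pi$ is a quotient of a Kummer cover, so the irreducible components of $\pi^{-1}(\Delta_i)$ are disjoint. Let $E$ be a connected component of the Cartier divisor $\pi^*\Delta_i$. Then $\Oc_E(E)=\Oc_E(\pi^*\Delta_i)$ and $(\pi^*A)^{m-1}\cdot E=|G_i|\,(A^{m-1}\cdot\Delta_i)$.

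Put $n=h^0(W,N\pi^*\Delta)$, so that $n\sim|G|\,\Delta^mN^m/m!$ as $N\to\infty$. The sections that vanish along $3Na_iE$ have codimension at most
\[
\sum_{j=0}^{3Na_i-1}h^0\big(E,\pi^*(N\Delta-j\Delta_i)\big)\leq3Na_i\,h^0(E,N\pi^*A)\sim\frac{3a_i|G_i|\,(A^{m-1}\cdot\Delta_i)}{(m-1)!}N^m .
\]
A point $w\in W$ lies on at most one such $E$ for each $i$. By the choice of $c$, we can fix $N$ such that for every $w$, the sections that vanish along $3Na_iE$ for all $E$ through $w$ form a subspace of dimension at least $n/2$. Viewed as rational functions, these sections vanish along $2N\pi^*\Delta$ in a neighbourhood of $w$.

Suppose that the points in question are dense. Let $\phi_1,\dots,\phi_n$ be a basis of $H^0(W,N\pi^*\Delta)$, viewed as rational functions. They are regular on the complement of $\pi^*\Delta$, which is proper over $V$, so they are integral over $\Oc(V)$. After enlarging $K$ and $S$, all the objects above are defined over $K$, and the $\phi_j$ take values in $\OKs$ at our points.

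Choose a sequence of these points such that every proper closed subset contains only finitely many of its terms. We may assume that it converges to a point $w_v\in W(K_v)$ for each $v\in S$. For a term of the sequence with image $x\in\Af^l(\OKs)$, let $y$ be the vector of values of the $\phi_j$, and put
\[
H_v=\max(1,\|x\|_v),\qquad H=\prod_{v\in S}H_v .
\]
By Northcott's theorem $H\to\infty$. A local equation for $\pi^*\Delta$ at $w_v$ has absolute value comparable to $H_v^{-1}$. So $\|y\|_v\ll H_v^N$, and there are independent linear forms $\ell_{v,1},\dots,\ell_{v,n}$ of which at least half satisfy $|\ell_{v,j}(y)|_v\ll H_v^{-2N}$. Hence
\[
\prod_{v\in S}\prod_{j=1}^n|\ell_{v,j}(y)|_v\ll H^{-Nn/2},\qquad\prod_{v\in S}\|y\|_v\ll H^N .
\]
By the subspace theorem with $\epsilon=1/4$, a non-zero linear combination of the $\phi_j$ vanishes at infinitely many terms of the sequence. This contradicts the choice of the sequence.
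\end{proof}

\section{Finiteness for perverse sheaves}

\begin{Prop}\label{p:constant}
Let $X$ be a smooth variety with dense integral points. Let $\Qc$ be a centred geometric sheaf of positive rank on $T\times X$ that remains simple on every connected finite \'etale cover of $X$. Then $\Phi$ is constant.
\end{Prop}

\begin{proof}
Suppose not. Let $V$ be the normalization of the closure of $\Phi(X)$ in the algebraic closure of its function field inside $k(X)$. Then $V$ is affine of positive dimension, and $\Phi$ factors through a dominant morphism $X\to V$ with connected general fibre. After shrinking, we have a smooth morphism $X^\circ\to V^\circ$ of smooth varieties that is a topological fibre bundle with connected fibres. Let $C$ be the fibre over a general $k$-point and let $\Gamma_0$ be the image of $\pi_1(C)$ in $\pi_1(X^\circ)$. Then $\Gamma_0$ is normal, with quotient $\pi_1(V^\circ)$. Embed $V$ into an affine space and choose $\overline V$ and $\Delta$ as in Section \ref{s:subspace}.

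For each $i$, choose a prime divisor $\widetilde\Delta_i$ on a smooth compactification of $X^\circ$ that dominates $\Delta_i$. Let $\gamma_i$ be an arc transversal to $\widetilde\Delta_i$ at a general point. Let $\Gamma_i\subseteq\pi_1(X^\circ)$ be the image of the fundamental group of a punctured tubular neighbourhood of a small Zariski open subset of $\widetilde\Delta_i$. The loop $\gamma_i$ is central in $\Gamma_i$. The image of $\Gamma_i$ in $\pi_1(V^\circ)$ has finite index $c_i$ in the corresponding group for $\Delta_i$, and the latter maps onto a decomposition group of $\Delta_i$ in every finite quotient.

The coordinates of $V$ are integral over those of $\Phi$, so $\Phi\circ\gamma_i$ has a pole. By Lemma \ref{l:vertices}, the arc $\gamma_i$ has two distinct vertices. Choose a vertex $p$ of $\gamma_i$ and write $W_i$ for the subspace $W_p$ of the fibre of $\HH_s$. It is stable under $\Gamma_i$, and its orbit under $\pi_1(X)$ is infinite by Proposition \ref{p:orbit}.

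We claim that $W_i$ is also stable under $\Gamma_0$, for very general $s$. Over a dense open subset of $C$, the restriction of $\Qc$ is, up to shift, a direct sum of geometric sheaves. This follows from the decomposition theorem for the restricted family. Their critical points are constant, because $\Phi$ is constant on $C$. Summands of rank $0$ do not contribute to $\HH_s$, and Proposition \ref{p:rigid} applies to the others. So the isomorphism class of $\HH_s|_C$ does not depend on $s$.

It follows that the image of $\CC[\Gamma_0]$ in the endomorphisms of the fibre of $\HH_s$ is an algebra $\CC[\Gamma_0]/I$, with $I$ independent of $s$. Conjugation by $\gamma_i$ acts on this algebra with finitely many eigenvalues, again independent of $s$. For very general $s$, none of them is a root of unity times $e^{2\pi i\langle s,p'-p''\rangle}$ for distinct vertices $p',p''$. The algebra is therefore contained in $\bigoplus_{p'}\End(W_{p'})$, which proves the claim. We now fix such an $s$.

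Let $c$ be the constant of Proposition \ref{p:subspace}. Choose more than $cc_i$ elements $g_j\in\pi_1(X)$ such that the subspaces $g_jW_i$ are distinct. In a basis adapted to $W_i$, the monodromy takes values in $\mathrm{GL}_e(R)$ for a finitely generated ring $R\subseteq\CC$. For $j\neq j'$ the matrix of $g_j^{-1}g_{j'}$ is not block triangular, and this remains true modulo a suitable maximal ideal of $R$. The elements that are block triangular modulo this ideal form a subgroup of finite index greater than $cc_i$ in $\pi_1(X)$. It contains the images of $\Gamma_0$ and $\Gamma_i$.

Let $G$ be the finite quotient through which $\pi_1(X)$ acts on the product of these coset spaces over all $i$. Since $\Gamma_0$ is normal, it acts trivially, so $G$ is also a quotient of $\pi_1(V^\circ)$. In the corresponding cover $W^\circ\to V^\circ$, the decomposition group of each $\Delta_i$ has index greater than $c$. The pull-back of this cover to $X^\circ$ extends to a finite \'etale cover of $X$. By the Chevalley--Weil theorem, a dense set of integral points of $X$ lifts to this cover over a single number field. The images of the lifts are dense in $W^\circ$, and they map to integral points of $V$. This contradicts Proposition \ref{p:subspace}.
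\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sheaves}]
On any connected finite \'etale cover of $X$, the number of constituents, counted with multiplicity, is at most the number of simple summands of $Ra_{x*}\CC$ for general $x$. Replace $X$ by a cover on which this number is maximal. Then every constituent remains simple on all further connected finite \'etale covers.

Write a constituent as $L[\dim H]\boxtimes\Qc$, as in Lemma \ref{l:positive}. After a further cover and a translation by a morphism $X\to T'$, the sheaf $\Qc$ is centred. By Proposition \ref{p:constant}, Lemma \ref{l:vertices} and Proposition \ref{p:rigid}, it is then of the form $Q\boxtimes\LL[\dim X]$ over a dense open subset. Undoing the translation, the fibre of our constituent at $x$ is a sum of copies of $t(x)\cdot(L[\dim H]\boxtimes Q)$, for a morphism $t\colon X\to T$. We do this for each of the finitely many constituents and apply proper base change.
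\end{proof}

\section{Canonically polarized pairs}

The summands in Theorem \ref{t:sheaves} may move by different translations. To show that they cannot do so for canonically polarized pairs, we need four further results. In (R1)--(R3), $B$ is a split torus, $h$ is the sum of the logarithmic heights of its coordinates, $u$ ranges over $B(\OKs)$, and $\epsilon>0$.
\begin{enumerate}[label=(R\arabic*)]
\item (Laurent \cite{Lau84}) A closed subvariety of $B$ with dense integral points is a coset of a subtorus.
\item (Evertse \cite{Eve84}) If $g$ is a Laurent polynomial whose Newton polytope has dimension $\dim B>0$, then there is a $\delta>0$ such that $\sum_{v\notin S}-\log|g(u)|_v\geq\delta h(u)$ for all $u$ outside a proper closed subset. This is the lower bound for non-degenerate sums of $S$-units, applied to the monomials of $g$.
\item (Levin \cite{Lev19}) If $g_1,g_2$ are coprime polynomials with coefficients in $\OKs$, then $\sum_{v\notin S}-\log\max(|g_1(u)|_v,|g_2(u)|_v)\leq\epsilon h(u)$ for all $u$ outside a proper closed subset.
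\item (Wei--Wu \cite[Theorem~A]{WW18}) A smooth quasi-projective variety that carries a log smooth family of canonically polarized pairs of maximal variation is of log general type.
\end{enumerate}

\begin{Th}\label{t:isotrivial}
Let $X$ be a smooth variety with dense integral points. Let $(\Yc,\Dc,a)$ be a canonically polarized $T$-pair over $X$ such that $a_x$ is generically finite onto its image for some $x$. Then the fibres over a dense open subset of $X$ are isomorphic to each other, up to translation in $T$.
\end{Th}

\begin{proof}
We may replace $X$ by a connected finite \'etale cover, and we may translate $a$ by a morphism $X\to T$. Let $n$ be the dimension of the fibres. Global logarithmic forms inject into cohomology, so $a_x$ is generically finite onto its image if and only if $H^n(T,\CC)\to H^n(U_x,\CC)$ is non-zero. This condition therefore holds for every $x$.

\smallskip\noindent\emph{Step 1: a torus of translations.}
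By Theorem \ref{t:sheaves}, we may assume after a translation that all $a_x$ have the same image $Z$. Let $P_1,\dots,P_l$ be the summands in that theorem with support $Z$, and normalize the $t_i$ so that they equal $1$ at a general $k$-point. Then the $t_i$ take values in the identity component $H$ of the stabilizer of $Z$.

Let $H_i\subseteq H$ be the identity component of the stabilizer of the isomorphism class of $P_i$. Let $\mathcal T_0\subseteq H^l$ be the subtorus generated by $\prod H_i$ and the diagonal, and write $H^l=\mathcal T_0\times\mathcal T_1$. After a cover, the $\mathcal T_0$-component of $t=(t_i)$ lifts to $H\times\prod H_i$. The part in $H$ can be removed by translating $a$, and the part in $\prod H_i$ has no effect. So we may assume that $t$ takes values in $\mathcal T_1$. By (R1), the closure $B$ of $t(X)$ is a subtorus. It has the following property.
\begin{enumerate}[label=$(*)$]
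\item For each $b\in B(\CC)$ there are only finitely many $b'\in B(\CC)$ such that $\bigoplus b'_i\cdot P_i$ is a translate of $\bigoplus b_i\cdot P_i$.
\end{enumerate}
Indeed, the $b'$ for which the summands are matched by a given permutation lie in finitely many cosets of $\mathcal T_0$.

\smallskip\noindent\emph{Step 2: descent to the function field of $B$.}
On a smooth dense open subset $Z^\circ\subseteq Z$, the $P_i$ are shifts of local systems with finite monodromy. Put
\[
\Omega=\{(z,b)\in Z\times B: b_i^{-1}z\in Z^\circ\text{ for all }i\}.
\]
This is smooth over $B$, with non-empty connected fibres. Let $\widetilde\Omega\to\Omega$ be a connected finite \'etale Galois cover that trivializes the pull-back of each $P_i$ under $(z,b)\mapsto b_i^{-1}z$.

Let $B'$ be the normalization of $B$ in the algebraic closure of $k(B)$ inside $k(\widetilde\Omega)$. It is Galois over $B$. It is unramified in codimension one, because $\widetilde\Omega\to B$ is smooth and surjective. So $B'\to B$ is an isogeny of tori. Replacing $B$ by $B'$, and $X$ by a cover, we may assume that the general fibre of $\widetilde\Omega\to B$ is connected. Property $(*)$ still holds.

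Let $x\in X(\CC)$ lie over the generic point. The cover $\widetilde\Omega_{t(x)}$ trivializes the permutation local system of $U_x\to Z$. Hence there is an intermediate cover $\Omega_1\to\Omega$ such that $U_x$ is birational to $(\Omega_1)_{t(x)}$ over $Z$. Since $a_x$ is proper, the extension of function fields determines $U_x$ up to proper birational equivalence. It therefore determines the log canonical ring, and so it determines $Y_x$. It also determines $U_x$, as the locus where $a_x$ is a morphism to $T$. Thus the geometric generic fibre of our family descends to a triple $(Y_B,D_B,a_B)$ over $k(B)$ with function field $k(\Omega_1)$.

If $B$ is a point, the theorem is proved. We assume that $\dim B>0$ and derive a contradiction.

\smallskip\noindent\emph{Step 3: good reduction along divisors that come from $X$.}
Let $\beta\subseteq B$ be a prime divisor that is dominated by a prime divisor of $X$. We claim that $(Y_B,D_B)$ extends over the generic point of $\beta$ to a smooth family with a relative normal crossings divisor and ample log canonical bundle.

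Such an extension is unique if it exists, being a relative log canonical model. So we may work over the strict henselization $R$ of $\Oc_{B,\beta}$. Pass to a finite cover of $X$ over whose function field the family is the pull-back of $(Y_B,D_B,a_B)$, and cut it down by general hyperplane sections until it is generically finite over $B$. This shows that the triple extends to a canonically polarized $T$-pair $(\Yc',\Dc',a')$ over a finite extension $R'$ of $R$. The cyclic group $\mu$ of $R'/R$ acts on this pair, by uniqueness.

The special fibre $Y_0$ of $\Yc'$ is generically finite over $Z$. The valuation that it defines thus lies over the valuation of the special fibre of $Z_{R'}$. Since $\Omega_1\to\Omega$ is finite \'etale, it is the valuation of a component of the special fibre of $\Omega_1\times_B\Spec R'$. The group $\mu$ acts trivially on that special fibre, and hence on $Y_0$. So $(\Yc',\Dc')$ is the base change of its quotient by $\mu$, and the claim follows.

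\smallskip\noindent\emph{Step 4: conclusion.}
By Step 3, the pair $(Y_B,D_B)$ spreads out to a family as above over an open subset $B^\circ\subseteq B$, such that no divisorial component of $B\setminus B^\circ$ is dominated by a divisor of $X$. This family has maximal variation. Indeed, a given variety has only countably many morphisms to $T$ up to translation, so by $(*)$ each isomorphism class occurs only countably often over a dense open subset of $B^\circ(\CC)$.

We apply (R4) on a finite \'etale cover of $B^\circ$ over which the boundary has simple normal crossings, and conclude that $B^\circ$ is of log general type. Let $g=0$ be an equation for the divisorial part of $B\setminus B^\circ$. This divisor is not stable under any subtorus of positive dimension, so the Newton polytope of $g$ has dimension $\dim B$.

The image under $t$ of the zero locus of $t^*g$ has codimension at least two in $B$. It is thus contained in the common zero locus of two coprime polynomials $g_1,g_2$. As $X$ is normal, $t^*g$ divides $(t^*g_1)^N$ and $(t^*g_2)^N$ for some $N$. After enlarging $K$ and $S$, the same holds on an integral model. For an integral point $x$ of $X$ and $u=t(x)\in B(\OKs)$ outside a proper closed subset, (R2) and (R3) give
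\[
\delta h(u)\leq\sum_{v\notin S}-\log|g(u)|_v\leq N\sum_{v\notin S}-\log\max(|g_1(u)|_v,|g_2(u)|_v)\leq N\epsilon h(u).
\]
For $\epsilon<\delta/N$ this forces $h(u)=0$, which leaves only finitely many $u$. But the points $t(x)$ are dense in $B$. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:shaf}]
We may take the components $\Dc_i$ irreducible. The bound on the complexity leaves finitely many possibilities for their number, for the Hilbert polynomials of $\Yc$ and the $\Dc_i$, and for the vectors $\rho_i=(\rho_{ij})\in\ZZ^r$ of orders of the $a^*z_j$ along $\Dc_i$. Fix these data. The function $a^*z_j$ is the same as a trivialization of $\Oc(\sum_i\rho_{ij}\Dc_i)$. So there is a quasi-projective scheme $\mathfrak X$ over $\ZZ$, lying over a product of Hilbert schemes, that parametrizes the embedded canonically polarized pairs with such a map $a$.

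By the valuative criterion, $a$ is proper if and only if no non-trivial linear relation with non-negative coefficients holds among the $\rho_i$ of components that have a common point. This is an open and closed condition on $\mathfrak X$, and we impose it. Then $\mathfrak X$ carries a universal canonically polarized $T$-pair.

Suppose that there are infinitely many classes as in the theorem, and choose one point of $\mathfrak X(\OKs)$ for each of them. Let $X$ be a resolution of an irreducible component of positive dimension of the Zariski closure of these points in $\mathfrak X_k$. Then $X$ has dense integral points. By Theorem \ref{t:isotrivial}, infinitely many of the chosen points belong to the same class, contrary to their choice.
\end{proof}

\end{document}
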